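# Holomorphic structures on vector bundles over compact complex surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every rank and on every compact complex surface, which topological complex vector bundles admit a holomorphic structure. The main case is that of non-algebraic elliptic surfaces, Kähler or not, with arbitrary singular and multiple fibres. There the least second Chern class is minus the maximal degree of a line subbundle of an explicit algebraic vector bundle on the base curve. We deduce uniform numerical existence bounds and determine the Chern classes of irreducible bundles on these surfaces. We also show that no criterion using only the topology and the Néron–Severi lattice is possible.

## 1. Introduction

Let $X$ be a compact connected complex surface, $a(X)$ its algebraic dimension, and $\chi_0=\chi(\mathcal O_X)$. Topological complex vector bundles of rank $r\ge2$ are classified by triples $(r,c,c_2)$, where $c=c_1$. The *existence problem* asks which of them are holomorphic. The condition $c\in NS(X)$ is necessary, and Schwarzenberger [Sch] proved it sufficient when $X$ is projective.

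From now on $X$ is non-projective and $c\in NS(X)$. Put
$$\Delta=\frac1r\Big(c_2-\frac{r-1}{2r}c^2\Big),\qquad 
\mathfrak m(r,c)=-\frac1{2r}\max\Big\{\sum_{j=1}^r\Big(\frac cr-\mu_j\Big)^2:\ \mu_j\in NS(X),\ \sum\mu_j=c\Big\}.$$
A torsion-free sheaf is *filtrable* if it has a filtration with factors of rank one. It is *irreducible* if it has no subsheaf of intermediate rank. Call a triple *exceptional* if $X$ is a K3 surface, $a(X)=0$, $c\in rNS(X)$ and $\Delta=1/r$. Bănică and Le Potier [BL] proved the following.

* **(BL1)** Every holomorphic vector bundle on $X$ has $\Delta\ge0$.
* **(BL2)** Filtrable bundles have $\Delta\ge\mathfrak m(r,c)$. Every non-exceptional triple with $\Delta\ge \mathfrak m(r,c)$ comes from a filtrable bundle.

### Previous results

The remaining range $0\le\Delta<\mathfrak m(r,c)$ has been studied one class of surfaces at a time.

* Aprodu, Brînzănescu and Toma [ABT] proved that $\Delta\geq0$ suffices on primary Kodaira surfaces.
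* Tori and K3 surfaces were treated in rank two by Toma [To] and Teleman–Toma [TT]. For higher rank see Kurihara–Yoshioka [KY], and also [PT].
* Teleman and Toma [TT] proved a blow-up inequality. They also settled class VII surfaces whose minimal model has $b_2=0$ or contains a cycle of rational curves. The announced proof of the global spherical shell conjecture [Op] would make this all of class VII. We do not use it.
* Brînzănescu and Moraru [BM] settled rank two on non-Kähler elliptic surfaces. A spectral construction in higher rank on principal elliptic bundles appears in [BHT].

To my knowledge, the problem remained open for general Kähler properly elliptic surfaces, even in rank two, and for general non-Kähler elliptic surfaces in rank at least three.

### The result

Suppose $X$ is minimal and $a(X)=1$. It has an elliptic fibration $\pi:X\to B$ over a curve of genus $g$. The Jacobian fibration $p:J\to B$ is a *projective* relatively minimal elliptic surface, with zero section $\sigma_0$ and fibre class $F$. Put
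$$N(J)=\operatorname{Pic}(J)/p^*\operatorname{Pic}^0(B).$$
The components $C_{b,i}$ of the fibre $X_b$ correspond to the components $\Theta_{b,i}$ of $J_b$, with $\Theta_{b,0}$ meeting $\sigma_0$. The labelling is given in §3.

A line bundle $L$ on $X$ has degree zero on the fibres and defines a section $\sigma_L$ of $J$. We shall see that there is a unique class $D_L\in N(J)$ of the form $\sigma_L+(\text{vertical divisor})$ with
$$D_L\cdot\Theta_{b,i}=L\cdot C_{b,i}\quad(i\ne0),\qquad D_L\cdot\sigma_0=-\chi(L).$$

Given a class $D$ with $D\cdot F>0$, replace $D$ by $D+(D\cdot\Theta)\Theta$ whenever a fibre component $\Theta$ has $D\cdot\Theta<0$. This process stops (§6). Write $D^+$ for an outcome; any outcome may be used below. Define
$$V(r,L)=p_*\mathcal O_J\big((D_L+(r-1)\sigma_0)^+\big).$$
This is an algebraic vector bundle of rank $r$ on $B$, defined up to a twist of degree zero.

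**Theorem A.** *Let $X$ be a non-projective compact complex surface, $r\ge2$ and $c\in NS(X)$. The topological bundle $(r,c,c_2)$ has a holomorphic structure if and only if it is not exceptional and is admissible in the following sense.*

1. *If $X$ is minimal and $a(X)=1$: for one, equivalently every, $L$ with $c_1(L)=c$, the bundle $V(r,L)$ has a line subbundle of degree at least $-c_2$.*
2. *If $X$ is a torus with $a(X)=0$: $\Delta\ge0$.*
3. *If $X$ is a K3 surface with $a(X)=0$: the vector $(r,c,r+c^2/2-c_2)$ is a sum of vectors $(r_j,\xi_j,s_j)\in\mathbb Z_{>0}\times NS(X)\times\mathbb Z$ with $\xi_j^2-2r_js_j\ge-2$.*
4. *If $X$ is minimal of class VII with $a(X)=0$: $2r^2\Delta\ge\sum k_i(r-k_i)$. Here $(e_i)$ is a basis of $H^2(X,\mathbb Z)/\mathrm{tors}$ with $e_i\cdot e_j=-\delta_{ij}$, and $k_i\in[0,r)$ is the residue of $c\cdot e_i$ modulo $r$.*
5. *If $f:X\to X'$ is the blow-up of a point, with exceptional curve $C$, write $c=f^*c'+(k+rl)C$ with $0\le k<r$. Then the triple on $X'$ of rank $r$, first Chern class $c'$ and discriminant $\Delta-k(r-k)/2r^2$ must be admissible.*

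These cases are exhaustive by the Enriques–Kodaira classification. The principal new result is case 1, together with its refinement prescribing the spectral curve (Theorem 6.1). Cases 2–5 are largely contained in the work cited above, and we include short proofs.

**Corollary B.** *Let $X$ be minimal with $a(X)=1$, let $r\geq2$, and let $c\in NS(X)$.*

1. *The triple $(r,c,c_2)$ is holomorphic if*
$$\Delta\ \ge\ \frac{r-1}{r^2}\Big(g-1+\frac{r+2}{2}\chi_0\Big).$$
2. *It comes from an irreducible bundle if $\Delta>\chi_0+(2g+\chi_0)/r$. Such a bundle is stable for every Gauduchon metric.*

Both bounds are independent of $c$. The theorem of [ABT] is contained in the case $g=1$, $\chi_0=0$ of part 1. Irreducible bundles with $c_2\gg0$ were known in rank two and on Kähler surfaces (see [PT, §2]). Their existence on elliptic surfaces with $g>1$ is raised again in [OV].

The non-numerical form of case 1 cannot be avoided.

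**Proposition C.** *There is a smooth family of minimal non-algebraic elliptic surfaces $X_t$, with a topological rank two bundle, such that for very general $t$ the subgroups $NS(X_t)$ and $NS(X_0)$ of $H^2$ coincide, but the bundle is holomorphic on $X_0$ and not on $X_t$.*

**Method.** We extend the spectral curve of a sheaf to a divisor on $J$ whose vertical part records the behaviour at every fibre. A semistable reduction removes that vertical part. Modifications along $(-2)$-curves then restore any vertical part for which the total divisor is relatively nef. The spectral construction follows [FMW, Br, BM], and the reduction is modelled on Langton's [La]. The last step imitates the description of the weights of an integrable highest weight module [Ka, §11.2], an analogy suggested by [Na].

## 2. Classes of sheaves

The intersection form on $NS(X)$ is negative semidefinite. Put $K(X)=\mathbb Z\oplus\operatorname{Pic}(X)\oplus\mathbb Z$. A coherent sheaf has the class $[E]=(\operatorname{rk}E,\det E,\chi(E))$, which is additive in exact sequences. Let $\mathrm{pt}=(0,\mathcal O_X,1)$. By Riemann–Roch, the class with rank $r$, determinant $L$ and second Chern class $c_2$ is
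$$v=[L]+(r-1)[\mathcal O_X]-c_2\,\mathrm{pt}.\tag{2.1}$$

A class of positive rank is *realizable* if it is the class of a torsion-free sheaf. Taking double duals shows that this means $v=[E]-l\,\mathrm{pt}$ with $E$ locally free and $l\ge0$. Realizability depends only on $(r,c,c_2)$, because the kernel of $c_1$ on $\operatorname{Pic}(X)$ is divisible. We first prove that realizable is equivalent to admissible. Local freeness is treated in §8.

We use two elementary facts throughout. The kernel of a surjection from a vector bundle onto a pure one-dimensional sheaf is a vector bundle. Every torsion-free sheaf has a filtration with irreducible torsion-free factors.

When $K_X$ is orthogonal to $NS(X)$, the Euler form is symmetric, and
$$\chi(v,v')=r\chi'+r'\chi-rr'\chi_0-c\cdot c',\qquad \chi(v,v)=r^2(\chi_0-2\Delta).\tag{2.2}$$

## 3. The spectral divisor

In §§3–6, $X$ is minimal and $a(X)=1$. We use Kodaira's theory of elliptic surfaces as in [BHPV, Ch. V] and [FM, Ch. I]. Every line bundle has degree zero on the fibres, and every curve is vertical. A multiple of $K_X$ is pulled back from $B$, so (2.2) applies. On $J$ we have $\chi(\mathcal O_J)=\chi_0$ and $K_J\equiv(2g-2+\chi_0)F$, and every section has square $-\chi_0$.

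**Lemma 3.1.** *A coherent sheaf $E$ on $X$ is locally free and semistable of degree zero along all but finitely many fibres.*

*Proof.* Outside finitely many fibres $E=E^{\vee\vee}$, so assume $E$ is locally free of rank $r>0$. Suppose it is unstable on $N$ smooth fibres. Choose a quotient bundle of negative degree on each, and take the kernel of the map from $E$ onto their sum. This raises $\chi$ by at least $N$ and preserves $c^2$. By (2.2) it lowers $\Delta$ by at least $N/r$. Now (BL1) bounds $N$. ∎

### Local models

Fix $b\in B$ and write $X_b=mT$, where $T=T_b=\sum a_iC_i$ is primitive. Choose $C_0$ with $a_0=1$, and a smooth point $x_0$ of $T$ on $C_0$. Let $U$ be a small disc about $b$, to be shrunk when needed.

**(N) The case $m=1$.** Choose a local section $s$ through $x_0$. The map $x\mapsto\mathcal O(x-s)$ identifies $X_U$ with $J_U$. Let $\Theta_i$ be the image of $C_i$.

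**(M) The case $m>1$.** Here $T$ and $J_b$ have type $I_n$, with $n\ge0$. Number the $C_i$ cyclically; if $n\le1$ the only index is $0$. Let $U'\to U$ be the cover of degree $m$ totally ramified at $b$, and let $Y$ be the normalization of $X_U\times_UU'$. Then $q:Y\to X_U$ is étale, and
$$q_*\mathcal O_Y=\bigoplus_{k=0}^{m-1}\mathcal O(-kT).$$
The central fibre $T'$ of $Y$ is non-multiple of type $I_{mn}$. Number its components $C'_j$ cyclically, compatibly with $q$.

A section $s$ through $C'_0$ identifies $Y$ with the minimal resolution of $J_U\times_UU'$. The resulting map $\rho:Y\to J_U$ has degree $m$. It maps $C'_{mi}$ birationally onto a component of $J_b$, which we call $\Theta_i$, and contracts the other components.

In both cases $C_i\mapsto\Theta_i$ preserves intersection numbers, and $J_b=\sum a_i\Theta_i$. For $y\in T$, let $I_y\subset\mathcal O_T$ be the ideal of $y$.

**Proposition 3.2.** *To each coherent sheaf $E$ on $X$ one can attach a divisor $D(E)$ on $J$, additively in exact sequences, with the following properties.*

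* **(a)** *On all but finitely many fibres, $D(E)$ cuts out the Jordan–Hölder factors of $E|_{X_b}$, with multiplicities.*
* **(b)** *$D(E)\cdot\Theta_i=c_1(E)\cdot C_i+\operatorname{rk}(E)\,\delta_{i0}$.*
* **(c)** *If $Q$ is supported on $T$ with cycle $\sum z_iC_i$, then $D(Q)=\sum z_i\Theta_i-(\chi(Q)+z_0)J_b$.*
* **(d)** *If $E$ is locally free, then $D(E)$ is effective. If moreover $E|_T(x_0)\otimes I_y$ has no cohomology for all but finitely many $y\in T$, then $D(E)$ has no component in $J_b$.*
* **(e)** *$D(E)\cdot\sigma_0=-\chi(E)$.*

The horizontal part $H$ of $D(E)$ is the *spectral curve* of $E$.

*Proof.* We first work over $U$, with coherent sheaves that are locally free and fibrewise semistable of degree zero over $U\setminus\{b\}$.

Let $P$ be a line bundle of fibre degree zero on $X_U$ that is not a Jordan–Hölder factor of $E$ on the general fibre. Define
$$\ell(E,P)=\operatorname{length}_bR^1\pi_*(E\otimes P^{-1})-\operatorname{length}_b\pi_*(E\otimes P^{-1}).$$
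For a divisor $Z$ supported on $T$, adding one component at a time and applying Riemann–Roch gives
$$\ell(E,P(-Z))=\ell(E,P)-(c_1(E)-rc_1(P))\cdot Z-rZ^2/2,\qquad r=\operatorname{rk}E.\tag{3.1}$$

*Step 1: case (N).* Let $\mathcal I$ be the ideal of the diagonal in $X_U\times_UX_U$. It is flat over both factors. Put
$$\Phi(E)=R\,\mathrm{pr}_{2*}(\mathrm{pr}_1^*E(s)\otimes\mathcal I)[1].$$
This takes exact sequences to triangles, and there is a triangle
$$\pi^*R\pi_*E(s)\longrightarrow E(s)\longrightarrow\Phi(E)\longrightarrow.\tag{3.2}$$

If $E$ is locally free, $\Phi(E)$ is locally a complex of two free modules of equal rank, in degrees $-1$ and $0$, whose formation commutes with base change. Its fibre at $y\in T$ computes the cohomology of $E|_T(x_0)\otimes I_y$. On a smooth fibre, $\Phi$ sends $\mathcal O(x-s)$ to $\mathcal O_x$. Hence, on a smooth fibre where $E$ is semistable, the determinant of the complex vanishes exactly on the Jordan–Hölder cycle.

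It follows that $\Phi(E)$ has torsion cohomology for every $E$ under consideration. Define $D(E)$ as the alternating sum of the one-dimensional cycles of its cohomology sheaves. Equivalently, it is the divisor of the canonical meromorphic section of $\det\Phi(E)$.

The preceding paragraph proves (a) and (d). Taking determinants in (3.2) gives (b). Taking cycles in (3.2) gives (c), since $\chi(Q(s))=\chi(Q)+z_0$. The derived restriction of $\Phi(E)$ to a section $t$ is $R\pi_*E(s-t)[1]$. Therefore
$$(D(E)\cdot t)_b=\ell(E,\mathcal O(t-s))\qquad\text{if }t\not\subset H.\tag{3.3}$$

*Step 2: the definition in case (M).* Step 1 defines $D(q^*E)$ on $Y$. Let $H'$ be its horizontal part. Then $H=\frac1m\rho_*H'$ extends the spectral curve of $E$ across $J_b$.

Say that a line bundle $P$ on $X_U$ has *type $i$* if $P\cdot C_j=\delta_{ij}-\delta_{0j}$. Then $P|_T\cong\mathcal O_T(y-x_0)$ for a unique smooth point $y$ of $T$ on $C_i$. Every such $y$ occurs. Indeed, $\operatorname{Pic}(X_U)\to\operatorname{Pic}(T)$ is onto by the exponential sequence, since $X_U$ retracts onto $T$ and coherent sheaves on $X_U$ have no $H^2$.

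The direct image of $q^*P(s)$ on $U'$ has rank one. Hence $q^*P\cong\mathcal O(t-s-Z)$ for a section $t$ and a divisor $Z$ supported on $T'$. For a multidegree $(d_j)$ on the cycle $T'$, the residue of $\sum jd_j$ modulo $mn$ is unchanged by vertical twists. So $t$ meets $C'_{mi}$, and $Z$ is determined by $i$ up to multiples of $T'$. Both statements are trivial when $n=0$.

The map $\rho\circ t$ descends to the section $\sigma_P$ of $J_U$, which meets $\Theta_i$. The point $\sigma_P(b)$ determines $q^*P|_{T'}$. By taking norms, it determines $P|_T$ up to $m$-torsion. Thus $\sigma_P(b)\notin H$ when $P|_T$ is general.

Suppose $\sigma_P\not\subset H$. By (3.1), twisting by $T$ does not change $\ell$. The formula for $q_*\mathcal O_Y$ then gives $\ell(q^*E,q^*P)=m\,\ell(E,P)$. Apply (3.1) and (3.3) on $Y$, noting that $H'=\rho^*H$ near $t$. We get
$$m\,\ell(E,P)=m\,(H\cdot\sigma_P)_b+\mu_i(E)+\lambda_i(E).\tag{3.4}$$
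Here $\mu_i(E)$ is the coefficient of $C'_{mi}$ in $D(q^*E)$. The term $\lambda_i(E)$ is a linear function of $\operatorname{rk}E$ and the numbers $c_1(E)\cdot C_j$, with coefficients depending only on $i$. So the integer
$$\nu_i(E)=\ell(E,P)-(H\cdot\sigma_P)_b$$
is independent of the choice of $P$ of type $i$. Define $D(E)=H+\sum\nu_i(E)\Theta_i$. This is additive, and by construction
$$(D(E)\cdot\sigma_P)_b=\ell(E,P).\tag{3.5}$$

*Step 3: the properties in case (M).* Property (c) follows from
$$\nu_i(Q)=-\chi(Q\otimes P^{-1})=z_i-z_0-\chi(Q).$$

For (d), take $P|_T$ general. Then $\pi_*(E\otimes P^{-1})=0$, so $\nu_i(E)$ is the length of $R^1\pi_*(E\otimes P^{-1})$ and is non-negative. Under the additional hypothesis, all the sheaves $E\otimes P^{-1}(-kT)|_T$ with $0\le k<m$ have no cohomology. The same then holds for $E\otimes P^{-1}|_{mT}$, so $\nu_i(E)=0$.

Property (b) holds for sheaves supported on $T$, by (c). Let $P$ have type $j$, so that $P|_T(x_0)\cong\mathcal O_T(x)$ for some $x$. The sections of $\mathcal O_T(x)$ are spanned by $1$, so $\mathcal O_T(x)\otimes I_y$ has no cohomology for $y\ne x$. By (d), $D(P)=\sigma_P$, and (b) holds for $P$. Every line bundle of fibre degree zero is a vertical twist of one of some type $j$. Hence (b) holds for all of these.

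It remains to prove (b) for the formal difference $\xi=E-\det E-(r-1)\mathcal O$. We have $\lambda_i(\xi)=0$, so (3.4) gives $\rho_*D(q^*\xi)=mD(\xi)$. By Step 1, $D(q^*\xi)$ is orthogonal to every $C'_j$. Therefore
$$mD(\xi)\cdot\Theta_i=D(q^*\xi)\cdot\rho^*\Theta_i=0.$$

*Step 4: globalization.* By Lemma 3.1 the construction applies to a global sheaf at every $b$. The horizontal parts glue, and vertical parts occur for only finitely many $b$.

If $\sigma_0\not\subset H$, sum (3.3) and (3.5) over all $b$, with $t=s$ and $P=\mathcal O$. The Leray spectral sequence gives (e). If $\sigma_0\subset H$, then $\pi_*E$ has positive rank, so $E$ contains $\pi^*M$ for a line bundle $M$ on $B$. By (a) and (d), $D(\pi^*M)=\sigma_0$. Since $\sigma_0^2=-\chi_0=-\chi(\pi^*M)$, property (e) follows by additivity and induction on the rank. ∎

An element of $N(J)$ is determined by its restriction to the generic fibre and its intersection numbers with $\sigma_0$ and the $\Theta_{b,i}$, $i\neq0$. This follows from Zariski's lemma. By (a) and Abel's theorem, $D(E)$ is linearly equivalent to $\sigma_{\det E}+(r-1)\sigma_0$ on the generic fibre. Hence $D$ induces a homomorphism
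$$\mathcal D:K(X)\to N(J).$$
We have $\mathcal D([L])=D_L$ and $\mathcal D(\mathrm{pt})=-F$. For $v$ as in (2.1),
$$\mathcal D(v)=D_L+(r-1)\sigma_0+c_2F.\tag{3.6}$$

**Lemma 3.3.** *Every element of $\ker\mathcal D$ has the form $(0,\mathcal O(\sum k_bT_b),0)$ with $k_b\in\mathbb Z$.*

*Proof.* Let $\mathcal D(r,L,\chi)=0$. Intersecting with $F$ and $\sigma_0$ gives $r=\chi=0$. Restricting to the generic fibre gives $\sigma_L=\sigma_0$. Then $\pi_*L$ has rank one, so $L=\mathcal O(Z)$ with $Z$ vertical. By (b), $Z$ is orthogonal to every fibre component. Apply Zariski's lemma. ∎

## 4. Bundles with a prescribed spectral curve

**Lemma 4.1.** *Every non-zero effective horizontal divisor $H$ on $J$ is the spectral curve of a vector bundle on $X$.*

*Proof.* First let $H=\sigma$ be a section. We represent it by a line bundle locally over $B$. In case (N), use $\mathcal O(\sigma-s)$.

In case (M), suppose $\sigma$ meets $\Theta_i$, and choose $P$ of type $i$. In the group law, $\sigma-\sigma_P$ meets the identity component of $J_b$. Multiplication by $m$ on the identity components is surjective and locally biholomorphic, so locally $\sigma-\sigma_P=m\tau$. Lift $\tau$ to a section $t$ of $Y$. Then $P\otimes\operatorname{Nm}_q\mathcal O(t-s)$ represents $\sigma$.

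These local bundles define a section of $R^1\pi_*\mathcal O_X^*$. Since $H^2(B,\mathcal O_B^*)=0$, it comes from a line bundle on $X$.

In general, direct sums reduce us to the case of an integral curve $H$. Let $B'$ be its normalization, and let $f:X''\to X$ be obtained by resolving $X\times_BB'$. The map $B'\to J$ gives a section of the Jacobian of the relatively minimal model of $X''\to B'$. Represent it by a line bundle, and pull this back to a line bundle $L$ on $X''$. Then $(f_*L)^{\vee\vee}$ has spectral curve $H$. ∎

**Lemma 4.2.** *A torsion-free sheaf is irreducible if and only if its spectral curve is integral.*

*Proof.* If the spectral curve is integral, additivity excludes subsheaves of intermediate rank.

Conversely, let $E$ be irreducible, let $H_1$ be a component of its spectral curve $H$, and let $E_1$ be a bundle with spectral curve $H_1$. On a general fibre $E_1$ and $E$ have a common Jordan–Hölder factor, so $\pi_*\mathcal Hom(E_1,E)$ has positive rank. This gives a non-zero map $E_1\otimes\pi^*M\to E$ for some line bundle $M$. Irreducibility forces $\operatorname{rk}E\le\operatorname{rk}E_1$, hence $H=H_1$. ∎

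**Proposition 4.3.** *Let $H$ be a non-zero effective horizontal divisor. There is a vector bundle $E$ with $D(E)=H$. Moreover, every class $v$ with $\mathcal D(v)=[H]$ is the class of such a bundle.*

*Proof.* Fix $b$. Choose positive rational numbers $\varepsilon_i$ with $\sum a_i\varepsilon_i=1$, and put
$$\Big|\sum z_iC_i\Big|=\Big|\sum z_i\Theta_i\Big|=\sum\varepsilon_iz_i.$$
For a sheaf $Q$ on $T$, let $|Q|$ be the value on its cycle. We use stability of pure sheaves on $T$ for the slope $\chi(Q)/|Q|$. Recall that $\omega_T\cong\mathcal O_T$ and $h^0(\mathcal O_T)=1$.

*Step 1: a family of stable sheaves.* Let $I\subset I_y$ have cycle $Z$ with $0<Z<T$. Then
$$\chi(\mathcal O_T/I)\ge\chi(\mathcal O_{T-Z})=-(T-Z)^2/2\ge1,$$
so $\chi(I)\le-1<-|Z|$. Proper subsheaves with cycle $T$ have $\chi<-1$. Thus $I_y$ is stable of slope $-1$, and $I_y^\vee=\mathcal Hom(I_y,\mathcal O_T)$ is stable of slope $1$.

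The space $\operatorname{Hom}(I_y,\mathcal O_T)=H^1(I_y)^*$ is one-dimensional, so $I_y$ determines $y$. The sheaves $I_y^\vee$ are therefore pairwise non-isomorphic.

*Step 2: removing the vertical part.* Start with a bundle from Lemma 4.1, and consider its locally free subsheaves that agree with it outside $T$. Choose one, $E$, minimizing $|D(E)_b|$, where $D(E)_b$ is the part of $D(E)$ in $J_b$. The minimum exists because these values are non-negative by (d) and have bounded denominators.

Put $G=E|_T(x_0)$, so that $\chi(G)=|G|=r$. Let $Q$ be a pure quotient of $G$. By (c), passing to $\ker(E\to Q(-x_0))$ changes $|D(E)_b|$ by $\chi(Q)-|Q|$. Minimality shows that $G$ is semistable of slope $1$.

By duality,
$$H^1(G\otimes I_y)^*=\operatorname{Hom}(G,I_y^\vee).$$
A non-zero map $G\to I_y^\vee$ is surjective and makes $I_y^\vee$ a Jordan–Hölder factor of $G$. This happens for only finitely many $y$. As $\chi(G\otimes I_y)=0$, property (d) gives $D(E)_b=0$. Treating finitely many fibres in this way, we reach $D(E)=H$.

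*Step 3: adjusting the determinant.* Let $D(E)=H$ and fix any $b$. Then $E$ is a minimizer in Step 2, so $G$ is semistable and $G\otimes I_y$ has no cohomology for general $y$. In particular $h^0(G)=r$.

The evaluation map $\mathcal O_T^r\to G$ is not an isomorphism, because $\chi(G)=r$. At a point $y$ where it degenerates, $H^0(G\otimes I_y)\ne0$. Hence there is a surjection $G\to I_y^\vee$. The bundle $E'=\ker(E\to I_y^\vee(-x_0))$ satisfies
$$[E']=[E]-(0,\mathcal O(T),0),\qquad D(E')=H,$$
the second equality by (c). This operation can be repeated.

Twisting by $\pi^*\mathcal O(b)$ also preserves $D(E)$, and adds $(0,\mathcal O(rmT),0)$ to the class. Combining the two operations, we can add any $(0,\mathcal O(\sum k_bT_b),0)$. Lemma 3.3 finishes the proof. ∎

**Corollary 4.4.** *We have $\mathcal D(v)\cdot\mathcal D(w)=-\chi(v,w)$. In particular $\mathcal D(v)^2=r^2(2\Delta-\chi_0)$.*

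*Proof.* Consider the symmetric form $\beta(v,w)=\mathcal D(v)\cdot\mathcal D(w)+\chi(v,w)$. By (b), (c) and (e), its radical contains $[\mathcal O_X]$ and the classes of all torsion sheaves. Modulo these, every class is the class of a line bundle $L$. By Step 2 above we may assume $D(L)=\sigma_L$. Then $\beta([L],[L])=\sigma_L^2+\chi_0=0$. So $\beta=0$. ∎

## 5. Reflections

Call a class *$H$-realizable* if it is the class of a torsion-free sheaf with spectral curve $H$. This property is preserved by subtracting $\mathrm{pt}$ and by twisting with vertical divisors.

**Lemma 5.1.** *Let $C\subset X$ be a $(-2)$-curve and $S=[\mathcal O_C(k)]$. Let $v$ be $H$-realizable of rank $r$, and put $n=\chi(v,S)=r(k+1)-c\cdot C$.*

1. *If $n>0$, then $v-S$ is $H$-realizable. If $n<0$, then $v+S$ is $H$-realizable.*
2. *The class $v-nS$ is $H$-realizable.*

*Proof.* We prove this for all $k$ and $H$ simultaneously. The involution $(r,L,\chi)\mapsto(r,L^{-1},\chi)$ sends $[E]$ to $[E^\vee]$ for a bundle $E$. It fixes $\mathrm{pt}$, preserves the Euler form, and sends $S$ to $-[\mathcal O_C(-k-2)]$. It exchanges $H$-realizability with $(-1)^*H$-realizability. So the assertions for $-n$ follow from those for $n$.

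Let $n>0$. Write $v=[E]-l\,\mathrm{pt}$ with $E$ locally free and $l\geq0$, and write $E|_C=\bigoplus\mathcal O_C(d_j)$. Then $n=\sum(k+1-d_j)$, so $d=\min d_j\le k$. The kernel of $E\to\mathcal O_C(d)$ shows that
$$v-S+(k-d)\,\mathrm{pt}\quad\text{is $H$-realizable.}\tag{5.1}$$
This proves part 1. We prove part 2 by induction on $|n|$, the cases $|n|\le1$ being known.

*Suppose $2\le n\le r$.* If $d=k$, at least $n$ of the $d_j$ equal $k$. Then $E$ surjects onto $\mathcal O_C(k)^n$, and we take the kernel.

If $d<k$, then $v'=v-S+\mathrm{pt}$ is $H$-realizable by (5.1), and $\chi(v',S)=n-2$. By induction, $v''=v-(n-1)S+\mathrm{pt}$ is $H$-realizable. Now $S+\mathrm{pt}=[\mathcal O_C(k+1)]$ and
$$\chi(v'',S+\mathrm{pt})=2-n+r>0.$$
By part 1, $v''-S-\mathrm{pt}=v-nS$ is $H$-realizable.

*Suppose $n>r$.* Twisting a class $w$ of rank $r$ by $\mathcal O(-C)$ gives
$$w(-C)=w-rS+(\chi(w,S)-r)\,\mathrm{pt}.$$
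Thus $\chi(v(-C),S)=n-2r$, which is smaller than $n$ in absolute value. By induction,
$$w=v(-C)-(n-2r)S=v-(n-r)S+(n-r)\,\mathrm{pt}$$
is $H$-realizable. Since $\chi(w,S)=2r-n$, we have $w(-C)=v-nS$. ∎

## 6. The elliptic existence theorem

We first check that the process defining $D^+$ stops. Each step preserves $D^2$ and subtracts a non-zero effective vertical divisor. Choose an ample $\mathbb Q$-divisor $A$ with $A\cdot F=D\cdot F$. By Zariski's lemma there is a vertical $\mathbb Q$-divisor $W$ such that $D-A-W$ is orthogonal to every fibre component. If $Z$ is vertical and $(D-Z)^2=D^2$, then
$$2A\cdot Z=(Z-W)^2-W^2\le-W^2.$$
This bounds the number of steps.

**Theorem 6.1.** *Let $v\in K(X)$ have rank $r>0$, and let $H$ be an effective horizontal divisor on $J$. Then $v$ is $H$-realizable if and only if*
$$\mathcal D(v)^+=[H+Z]\quad\text{in }N(J)$$
*for some effective vertical divisor $Z$. If this holds and $H$ is not a multiple of a section, the sheaf can be chosen locally free.*

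*In particular, for $r\geq2$, the class $v$ comes from an irreducible vector bundle if and only if the equality holds with $H$ integral.*

*Proof.* For a component $\Theta=\Theta_i$ of a reducible fibre, put $S_\Theta=[\mathcal O_{C_i}(-1-\delta_{i0})]$. Proposition 3.2(b),(c) gives
$$\mathcal D(S_\Theta)=\Theta,\qquad\chi(v,S_\Theta)=-\mathcal D(v)\cdot\Theta.$$
So the involution $v\mapsto v-\chi(v,S_\Theta)S_\Theta$ induces $D\mapsto D+(D\cdot\Theta)\Theta$. It preserves $H$-realizability by Lemma 5.1(2). To prove the equivalence, we may therefore assume that $\mathcal D(v)=\mathcal D(v)^+$.

If $v=[E]-l\,\mathrm{pt}$, where $E$ is a bundle with spectral curve $H$ and $l\ge0$, then $\mathcal D(v)=[D(E)]+lF$. This has the required form by Proposition 3.2(d).

Conversely, suppose $\mathcal D(v)=[H+Z]$. Call a divisor $Z_1$ with $0\le Z_1\le Z$ *attained* if every class $w$ with $\mathcal D(w)=[H+Z_1]$ is $H$-realizable. By Proposition 4.3, $0$ is attained. Let $Z_1$ be a maximal attained divisor, and put $Z_2=Z-Z_1$.

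Suppose $Z_2^2<0$. Some component $\Theta$ of $Z_2$ has $Z_2\cdot\Theta<0$, and it lies in a reducible fibre. Since $\mathcal D(v)\cdot\Theta\ge0$, we get $(H+Z_1)\cdot\Theta>0$. Let $w$ be any class with $\mathcal D(w)=[H+Z_1+\Theta]$. Then $w-S_\Theta$ is $H$-realizable and $\chi(w-S_\Theta,S_\Theta)<0$. By Lemma 5.1(1), $w$ is $H$-realizable. This contradicts maximality.

Hence $Z_2^2=0$, so $Z_2$ is a sum of $l\ge0$ full fibres. Then $v+l\,\mathrm{pt}$ is $H$-realizable, and so is $v$.

For local freeness, let $E$ be a bundle whose spectral curve $H$ is not a multiple of a section. It suffices to construct a bundle of class $[E]-\mathrm{pt}$ with the same spectral curve. On a general fibre $X_{b_1}$, the bundle $E$ has a quotient $M_1\oplus M_2$, where $M_1,M_2$ are distinct line bundles of degree zero. Let $M$ be a line bundle of degree one on that fibre. Non-zero maps $M_j\to M$ vanish at distinct points, so $E$ surjects onto $M$.

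Take the kernel. Then take kernels of surjections onto line bundles of degree zero on $r-1$ further general fibres $X_{b_2},\dots,X_{b_r}$. Finally, twist by the pull-back of an $r$-th root of $\mathcal O_B(b_1+\dots+b_r)$. The result is a bundle of class $[E]-\mathrm{pt}$ with spectral curve $H$.

The last assertion follows from Lemma 4.2. ∎

Reflections fix $F$, so (3.6) gives
$$\mathcal D(v)^+=(D_L+(r-1)\sigma_0)^++c_2F.$$
This class contains an effective divisor exactly when $H^0(B,V(r,L)\otimes M)\ne0$ for some line bundle $M$ of degree $c_2$. Hence **realizable is equivalent to admissible in case 1 of Theorem A**.

## 7. Realizability on the other surfaces

### Blow-ups

The necessity here is the inequality of [TT]. After a twist, $c=f^*c'+kC$ with $0\le k<r$. By Riemann–Roch, the two triples in case 5 have the same Euler characteristic.

If $E$ is a bundle on $X$, then $f_*E$ is torsion-free and $\chi(f_*E)\ge\chi(E)$. So realizability on $X$ implies realizability on $X'$.

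Conversely, let $E'$ be a bundle on $X'$. Then $f^*E'(C)/f^*E'\cong\mathcal O_C(-1)^r$. The preimage of a summand $\mathcal O_C(-1)^k$ is a vector bundle with first Chern class $f^*c_1(E')+kC$ and Euler characteristic $\chi(E')$. This proves case 5. It also shows that a locally free realization on $X'$ gives one on $X$.

### Class VII

Here $\chi_0=0$, $NS(X)=H^2(X,\mathbb Z)$ and $K_X^2=-b_2$. The intersection form is negative definite, hence diagonal by Donaldson's theorem [D2]. Since $K_X$ is characteristic, its coordinates are odd, and $K_X^2=-b_2$ forces them to be $\pm1$. Choose signs so that $K_X=\sum e_i$ modulo torsion. A line bundle of class $\sum l_ie_i$ then has
$$\chi=-\tfrac12\sum l_i(l_i-1)\le0.$$

An irreducible sheaf $G$ of rank at least two has $H^0(G)=0$ and $H^2(G)^*=\operatorname{Hom}(G,K_X)=0$. So $\chi(G)\le0$. By filtration, every torsion-free sheaf has $\chi\le0$.

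Twist so that $c=\sum k_ie_i$ modulo torsion, with $0\le k_i<r$. The products $k_i(r-k_i)$ are those of case 4, and Riemann–Roch gives
$$\chi=\frac1{2r}\sum k_i(r-k_i)-r\Delta.$$
This proves necessity. For sufficiency, write $c$ as a sum of $r$ classes with all coordinates in $\{0,1\}$. The corresponding direct sum of line bundles has $\chi=0$. In particular, every realizable triple has $\Delta\ge\mathfrak m(r,c)$.

### Tori and K3 surfaces

On a torus, necessity is (BL1). On a K3 surface, an irreducible sheaf $G$ is simple, because its non-zero endomorphisms are injective. Serre duality gives $\chi(G,G)\le2$, and a filtration with irreducible factors gives the decomposition in case 3.

For sufficiency in both cases, it is enough to realize every class $v$ with $r>0$ and $\chi(v,v)\le\chi_0$. We use the following theorem of Mukai and Yoshioka (see [Yo] and [KLS, §2.4]). On a projective K3 or abelian surface, such a class is represented by a semistable sheaf for every generic polarization. The non-primitive case follows from the primitive case by direct sums.

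The period of $X$ is a positive two-plane in $c^\perp\subset H^2(X,\mathbb R)$. Approximate it by rational two-planes in $c^\perp$. The local Torelli theorem gives complex structures $X_n\to X$ such that $H^{1,1}(X_n,\mathbb R)$ is defined over $\mathbb Q$ and contains $c$. Choose Kähler metrics on $X_n$, with rational generic classes, converging smoothly to a Kähler metric on $X$.

Take a semistable sheaf with the invariants of $v$ on $X_n$. Let $E_n$ be the double dual of its graded sheaf for slope stability. It is polystable, with $c_1(E_n)=c$ and $0\le\Delta(E_n)\le\Delta(v)$. Passing to a subsequence, we may fix its topological type.

By [D1], $E_n$ carries a Hermitian–Einstein connection. The trace of its curvature is harmonic, and the trace-free part is anti-self-dual of fixed energy. Uhlenbeck's compactness and removable singularity theorems [DK, §4.4] give a subsequence converging, up to gauge and outside a finite set, to a smooth connection on a bundle $E_\infty$ over $X$. This bundle has $c_1(E_\infty)=c$ and $c_2(E_\infty)\le c_2(v)$. The limit curvature has type $(1,1)$ on $X$, so $E_\infty$ is holomorphic. Hence $v$ is realizable.

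## 8. Proofs of Theorem A and Corollary B

We have shown that admissible is equivalent to realizable. By (BL2), Theorem A follows from the next two lemmas.

**Lemma 8.1.** *A realizable triple with $\Delta<\mathfrak m(r,c)$ comes from a vector bundle.*

*Proof.* Consider first a blow-up, with $c=f^*c'+kC$ and $0\le k<r$. Adding $C$ to $k$ of the classes $f^*\mu_j$ shows that
$$\mathfrak m(r,c)\le\mathfrak m(r,c')+k(r-k)/2r^2.$$
The hypothesis therefore passes to $X'$. By §7 we may assume that $X$ is minimal. On a class VII surface there is nothing to prove.

If $a(X)=1$, a sheaf with these invariants is not filtrable, by (BL2) applied to its double dual. By Lemma 4.2 its spectral curve is not a multiple of a section. Theorem 6.1 applies.

Let $X$ be a torus or a K3 surface. Replace a realizing sheaf by the direct sum of the double duals of its irreducible factors. This does not increase $c_2$. Since $\Delta<\mathfrak m$, some summand $G$ has rank $r'\ge2$. It suffices to raise $c_2(G)$ by any $l>0$ while keeping a vector bundle.

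Let $G'$ be the kernel of a surjection from $G$ onto the structure sheaf of $l$ distinct points. It is irreducible, hence simple. Simple sheaves on tori and K3 surfaces have unobstructed deformations ([Mu]; see [BF, §7] for the analytic setting).

The trace maps $H^2(\mathcal End\,G')=H^2(\mathcal End\,G)$ isomorphically onto $H^2(\mathcal O_X)$. So $H^2(\mathcal End\,G')\to\operatorname{Ext}^2(G',G')$ is injective, and the local-to-global sequence shows that
$$\operatorname{Ext}^1(G',G')\to H^0(\mathcal Ext^1(G',G'))$$
is onto. Near each singular point, $G'$ is the cokernel of
$$(z_1,z_2,0,\dots,0):\mathcal O\to\mathcal O^{r'+1}.$$
Choose a one-parameter deformation whose first-order term has a unit in the third entry at each of these points. For small non-zero parameter the deformed maps vanish nowhere, so the deformed sheaf is locally free. ∎

**Lemma 8.2** (cf. [BL])**.** *An exceptional triple does not come from a vector bundle.*

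*Proof.* After a twist, such a bundle $E$ has $c=0$ and $c_2=1$. For its irreducible factors $G_j$, the numbers
$$-\mathrm{ch}_2(G_j)=r_j\Delta(G_j)-c_1(G_j)^2/2r_j$$
are non-negative integers with sum $1$. If $r_j\ge2$, then $\chi(G_j,G_j)\le2$ gives $r_j\Delta(G_j)\ge r_j-1/r_j>1$, which is impossible. So all factors have rank one.

Since $NS(X)$ is negative definite and $c=0$, one factor is an ideal sheaf $\mathcal I_x$ and the others are $\mathcal O_X$. We have $\operatorname{Ext}^1(\mathcal O_X,\mathcal O_X)=\operatorname{Ext}^1(\mathcal I_x,\mathcal O_X)=0$. Hence $E$ has a saturated subsheaf $\mathcal O_X^j\oplus\mathcal I_x$. But saturated subsheaves of a vector bundle are reflexive. ∎

This proves Theorem A.

*Proof of Corollary B.* Let $D$ be a divisor representing $\mathcal D(v)^+$, and put $V=p_*\mathcal O_J(D)$.

(1) The sheaf $R^1p_*\mathcal O_J(D)$ is torsion, so $\chi(V)\ge\chi(\mathcal O_J(D))$. Riemann–Roch and Corollary 4.4 give
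$$\deg V\ge r^2\Delta-\tfrac12(r-1)(r+2)\chi_0\ge(r-1)(g-1).$$
By the theorem of Mukai and Sakai [MS], $V$ has a line subbundle of degree $d$ with $\deg V-rd\le(r-1)g$. Thus $rd\ge1-r$, so $d\ge0$. The triple is admissible.

(2) Let $\Gamma\subset J$ be an integral horizontal curve of degree $h$ over $B$. Proposition 4.3, Corollary 4.4 and (BL1) give $\Gamma^2\ge-h^2\chi_0$. The class $D/r-\Gamma/h$ is orthogonal to $F$, so its square is non-positive. Hence
$$D\cdot\Gamma\ge rh(\Delta-\chi_0).$$
The hypothesis now shows that $D-2F-K_J\equiv D-(2g+\chi_0)F$ is nef and has positive square.

By Kawamata–Viehweg vanishing, $H^0(\mathcal O_J(D))$ surjects onto the sections over any two distinct smooth fibres. Since $r\ge2$, the fixed part of $|D|$ is vertical. The two fibres map onto curves in disjoint linear subspaces, so the moving part is not composed with a pencil. By Bertini's theorem its general member is integral. Apply Theorem 6.1. ∎

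## 9. Proof of Proposition C

Let $A=\mathbb C^*/\tau^{\mathbb Z}$ be an elliptic curve without complex multiplication. Put
$$W=\mathrm{pr}_{1*}\mathcal O_{A\times A}(\text{diagonal}+A\times\{0\}).$$
This bundle has rank two and degree one, and $R=\mathbb P(W)=\operatorname{Sym}^2A$. The group $NS(R)$ is generated by a section $\xi$ with $\xi^2=1$ and a fibre $\varphi$. We have $K_R\equiv-2\xi+\varphi$. Every curve has class $x\xi+y\varphi$ with $x\ge0$ and $x+2y\ge0$.

A line bundle of class $5\xi-\varphi$ is very ample by Reider's theorem. Indeed, its class is $K_R+(7\xi-2\varphi)$, and $7\xi-2\varphi$ has square $21$ and degree at least $3$ on every curve. Let $B_0$ be a very general member of its linear system. Then $-K_R\cdot B_0=3$, the curve $B_0$ has genus $7$, and $f_0:B_0\to A$ has degree $5$.

We claim that $\operatorname{Hom}(\operatorname{Jac}B_0,A)=\mathbb Zf_{0*}$. Since $B_0$ is very general, the monodromy translates of a homomorphism $u$ are again homomorphisms. They induce maps $B_0\to A$ of the same degree, so they are finite in number. Thus $u^*H^1(A)$ is fixed by a power of each Picard–Lefschetz transvection, and is orthogonal to the vanishing cycles. It therefore comes from $H^1(R,\mathbb Q)=H^1(A,\mathbb Q)$. Since $\operatorname{End}A=\mathbb Z$ and $f_0$ is onto on integral $H_1$, the claim follows.

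Let $f_t:B_t\to A$ be the local universal deformation of the cover $f_0$. Its base is smooth of dimension $12$. Choose a holomorphic family of line bundles of degree one on the $B_t$. Let $X_t$ be the complement of the zero section modulo $\tau^{\mathbb Z}$. This is a minimal non-Kähler principal elliptic bundle with Jacobian $B_t\times A$. Its second cohomology is torsion-free, and by [ABT, §1],
$$H^2(X_t,\mathbb Z)=H^1(B_t,\mathbb Z)\otimes H^1(A,\mathbb Z),\qquad NS(X_t)=\operatorname{Hom}(\operatorname{Jac}B_t,A).$$
The maps $f_t$ define a constant class $c$ with $c^2=-10$. We have $NS(X_t)=\mathbb Zc$ for $t=0$, hence also for very general $t$.

Consider the triple $(2,c,-1)$. Choose $L$ such that $\sigma_L$ is the graph of $f_t$. Then $D_L=\sigma_L$ and $V(2,L)=f_t^*W$. Line subbundles of $f_t^*W$ of degree $d$ correspond to lifts $h:B_t\to R$ of $f_t$ with $\deg h^*(-K_R)=5-2d$. By Theorem A, the triple is holomorphic on $X_t$ exactly when there is a lift with $\deg h^*(-K_R)\le3$. For $t=0$ the inclusion is such a lift.

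Any such lift is birational onto its image. Otherwise, as $5$ is prime, it would factor through a section $\Sigma$ of $R$, giving $\deg h^*(-K_R)=5\Sigma^2\ge5$.

By the Arbarello–Cornalba lemma [ACG, Ch. XXI, §9], an effectively parametrized family of such maps has dimension at most $h^0(N_h/\text{torsion})$ at a general member, where $N_h$ is the normal sheaf. The line bundle $N_h/\text{torsion}$ has degree at most $12+3=15$ on a curve of genus $7$, so it has at most $9$ independent sections. Since $9<12$, no such lift exists for very general $t$. ∎

## References

[ABT] M. Aprodu, V. Brînzănescu, M. Toma, *Holomorphic vector bundles on primary Kodaira surfaces*, Math. Z. 242 (2002); arXiv:math/9909136.

[ACG] E. Arbarello, M. Cornalba, P. Griffiths, *Geometry of Algebraic Curves II*, Springer, 2011.

[BF] R.-O. Buchweitz, H. Flenner, *A semiregularity map for modules and applications to deformations*, Compositio Math. 137 (2003).

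[BHPV] W. Barth, K. Hulek, C. Peters, A. Van de Ven, *Compact Complex Surfaces*, 2nd ed., Springer, 2004.

[BHT] V. Brînzănescu, A. Halanay, G. Trautmann, *Vector bundles on non-Kähler elliptic principal bundles*, arXiv:1008.3365.

[BL] C. Bănică, J. Le Potier, *Sur l'existence des fibrés vectoriels holomorphes sur les surfaces non-algébriques*, J. Reine Angew. Math. 378 (1987).

[BM] V. Brînzănescu, R. Moraru, *Holomorphic rank-2 vector bundles on non-Kähler elliptic surfaces*, Ann. Inst. Fourier 55 (2005); arXiv:math/0306191.

[Br] T. Bridgeland, *Fourier–Mukai transforms for elliptic surfaces*, J. Reine Angew. Math. 498 (1998).

[D1] S. Donaldson, *Anti self-dual Yang–Mills connections over complex algebraic surfaces and stable vector bundles*, Proc. London Math. Soc. 50 (1985).

[D2] S. Donaldson, *The orientation of Yang–Mills moduli spaces and 4-manifold topology*, J. Differential Geom. 26 (1987).

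[DK] S. Donaldson, P. Kronheimer, *The Geometry of Four-Manifolds*, Oxford, 1990.

[FM] R. Friedman, J. Morgan, *Smooth Four-Manifolds and Complex Surfaces*, Springer, 1994.

[FMW] R. Friedman, J. Morgan, E. Witten, *Vector bundles over elliptic fibrations*, J. Algebraic Geom. 8 (1999).

[Ka] V. Kac, *Infinite Dimensional Lie Algebras*, 3rd ed., Cambridge, 1990.

[KLS] D. Kaledin, M. Lehn, C. Sorger, *Singular symplectic moduli spaces*, Invent. Math. 164 (2006).

[KY] K. Kurihara, K. Yoshioka, *Holomorphic vector bundles on non-algebraic tori of dimension 2*, Manuscripta Math. 126 (2008).

[La] S. Langton, *Valuative criteria for families of vector bundles on algebraic varieties*, Ann. of Math. 101 (1975).

[MS] S. Mukai, F. Sakai, *Maximal subbundles of vector bundles on a curve*, Manuscripta Math. 52 (1985).

[Mu] S. Mukai, *Symplectic structure of the moduli space of sheaves on an abelian or K3 surface*, Invent. Math. 77 (1984).

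[Na] H. Nakajima, *Instantons on ALE spaces, quiver varieties, and Kac–Moody algebras*, Duke Math. J. 76 (1994).

[Op] OpenAI, *Global Spherical Shells on Minimal Surfaces of Class VII*, preprint, 2026, github.com/openai/math.

[OV] L. Ornea, M. Verbitsky, *Coherent sheaves on subvarieties in Hopf manifolds*, arXiv:2606.06072.

[PT] A. Perego, M. Toma, *Moduli spaces of bundles over nonprojective K3 surfaces*, Kyoto J. Math. 57 (2017).

[Sch] R. L. E. Schwarzenberger, *Vector bundles on algebraic surfaces*, Proc. London Math. Soc. 11 (1961).

[To] M. Toma, *Stable bundles with small $c_2$ over 2-dimensional complex tori*, Math. Z. 232 (1999).

[TT] A. Teleman, M. Toma, *Holomorphic vector bundles on non-algebraic surfaces*, C. R. Math. Acad. Sci. Paris 334 (2002); arXiv:math/0201236.

[Yo] K. Yoshioka, *Moduli spaces of stable sheaves on abelian surfaces*, Math. Ann. 321 (2001).
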